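\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\SEP}{\mathrm{SEP}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{rem}{Remark}

\title{Extending Lipschitz Maps into $L_q$ Nearly Optimally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the finite Lipschitz extension problem, a $1$-Lipschitz map is given on $n$ points of a metric space and has to be extended to the whole space with a small Lipschitz constant. Johnson and Lindenstrauss \cite{JL} achieved the constant $O(\sqrt{\log n})$ for maps into Hilbert space. For maps into $L_q$ with a fixed $q>2$, the best known bound has been $O(\log n/\log\log n)$, which holds for every Banach space.

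We prove the bound $O(\sqrt{\log n})$ for all $2\le q<\infty$, with a constant independent of $q$. The exponent $\frac12$ is optimal for each $q$. The extension is an average of Steiner points of nested boxes, and the boxes are found by a randomized cutting plane method. The same method shows that the largest separation modulus of an $n$-point subset of $L_q$ is $\Theta(\min(\sqrt{q\log n},\log n))$, improving the bound $O(q^2\sqrt{\log n})$ of Naor and Ren.
\end{abstract}

\section{Introduction}

This paper is about \emph{Lipschitz extension from finite sets}. We are given a metric space $(X,d)$, a subset $A\subseteq X$ with at most $n$ points, a Banach space $Z$, and a $1$-Lipschitz map $f:A\to Z$. The goal is a map $F:X\to Z$ which agrees with $f$ on $A$ and satisfies
\[
\|F(x)-F(y)\|\le L\cdot d(x,y)\qquad\text{for all }x,y\in X.
\]
We write $e_n(X,Z)$ for the infimum of those $L$ which can be achieved for all $A$ and $f$.

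Johnson and Lindenstrauss \cite{JL} introduced their dimension reduction lemma in order to prove that $e_n(X,L_2)=O(\sqrt{\log n})$ for every $X$. Mendel and Naor \cite{MN} extended this to targets with modulus of convexity of power type $2$, which covers $L_q$ for $1<q\le2$. See \cite{Naor26,OpenAI} for recent progress on maps into $L_1$. For an arbitrary target, Lee and Naor \cite{LN} improved the $O(\log n)$ bound of \cite{JLS} to $O(\log n/\log\log n)$.

For $2<q<\infty$ a polynomial gap has remained. The best known lower bound is
\begin{equation}\label{eq:lower}
e_n(\ell_1,L_q)\ge c(q)\sqrt{\frac{\log n}{\log\log n}}
\end{equation}
with $c(q)>0$; see \cite{JL} and \cite[Section 1.3]{NRab}. In their survey of open cases, Naor and Rabani \cite[Section 1.3]{NRab} point out that nothing better than the Lee--Naor bound was known for these targets, even when $X=\ell_1$ or when $X=\ell_p$ with $p>2$. Naor and Ren \cite{NRen} have since obtained $O(p^2\sqrt{\log n})$ for $X=L_p$ with $2<p<\infty$. Their argument uses the geometry of the source, so it does not apply to $\ell_1$ or to a general metric space.

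\subsection{Notation and a Reduction}

Throughout, $n\ge2$ and $2\le q<\infty$. Scalars are real, logarithms are natural, and the constants in $O(\cdot)$, $\Omega(\cdot)$, $\Theta(\cdot)$ are universal. We write $t_+=\max(t,0)$ and $[t]_0^1=\min(t_+,1)$. Absolute values of vectors and inequalities between vectors are taken coordinatewise. For $x\in X$, let $\rho(x)=d(x,A)$ and fix a nearest point $a(x)\in A$.

The \emph{affinity} of two finitely supported probability measures is
\[
\Aff(\nu,\nu')=\sum_z\sqrt{\nu(z)\nu'(z)}=1-\frac12\sum_z\Big(\sqrt{\nu(z)}-\sqrt{\nu'(z)}\Big)^2 .
\]

It is enough to approximate $f$ at one scale at a time. This is a standard Whitney-type argument, in the spirit of \cite{JLS,LN}, and we prove it in the appendix.

\begin{lem}\label{lem:reduction}
Let $f:A\to Z$ be $1$-Lipschitz and let $L\ge1$. Suppose that for each $r>0$ there is a map $F_r:\{x\in X:\rho(x)\le4r\}\to Z$ such that, for all $x,y$ in its domain,
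\begin{itemize}\itemsep1pt
\item[(i)] $\|F_r(x)-f(a(x))\|\le Lr$;
\item[(ii)] $\|F_r(x)-F_r(y)\|\le L\,d(x,y)$ if $d(x,y)\le r$.
\end{itemize}
Then $f$ has a $25L$-Lipschitz extension to $X$.
\end{lem}

\subsection{Our Results}

Our main result is the Johnson--Lindenstrauss extension theorem for all $q\ge2$.

\begin{thm}\label{thm:main}
For every metric space $X$, every $2\le q<\infty$, and $L_q$ over any measure space,
\[
e_n(X,L_q)=O\Big(\min\Big(\sqrt{\log n},\ 1+\frac{\log n}{q}\Big)\Big).
\]
\end{thm}

Together with \eqref{eq:lower}, this shows that both $e_n(\ell_1,L_q)$ and $\sup_Xe_n(X,L_q)$ equal $(\log n)^{1/2-o(1)}$ for each fixed $q$. We do not close the remaining factor $\sqrt{\log\log n}$, and we do not claim that the dependence on $q$ is optimal.

Our second result is tight in both parameters. The \emph{separation modulus} $\SEP(S)$ of a finite metric space \cite{Bartal} is the infimum of those $\sigma$ with the following property. For each $D>0$ there is a random partition of $S$ into parts of diameter at most $D$ which separates any two points $u,v$ with probability at most $\sigma\,d(u,v)/D$. Let $\SEP^n(L_q)$ be the supremum of $\SEP(S)$ over subsets $S\subseteq L_q[0,1]$ with at most $n$ points. The order of $\SEP^n(L_2)$ is $\sqrt{\log n}$ \cite{CCGGP}. For $q>2$, Naor and Ren \cite{NRen} proved the same order with a constant depending on $q$. The bound $O(q^4\sqrt{\log n})$ appears in \cite{KPS}, and the final version of \cite{NRen} gives $O(q^2\sqrt{\log n})$.

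\begin{thm}\label{thm:sep}
For all $2\le q<\infty$ we have $\SEP^n(L_q)=\Theta\big(\min(\sqrt{q\log n},\,\log n)\big)$.
\end{thm}

The proof has two parts, each modeled on one half of the work of Bubeck, Klartag, Lee, Li and Sellke \cite{BKLLS} on chasing nested convex bodies. Their first observation is that the Steiner point moves little along a nested family, because the support function is monotone and its changes telescope. In Section~\ref{sec:steiner} we attach a nested family of boxes to each $x\in X$. The families of nearby points interlace, and the telescoping then gives a Lipschitz estimate. Their second algorithm repeatedly cuts a body at a weighted center and charges each cut to a loss of volume. In Sections~\ref{sec:boxes} and~\ref{sec:cutting} we find our boxes by a randomized scheme of this kind, with medians as centers and entropy in place of log-volume. Theorem~\ref{thm:sep} is proved in Section~\ref{sec:sep}.

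\section{The Steiner Point of Nested Boxes}\label{sec:steiner}

A \emph{box} in $\R^N$ is a product of nonempty compact intervals. Its Steiner point is its center. In terms of the support function $h_K(\theta)=\max_{z\in K}\langle\theta,z\rangle$, this is
\[
s(K)=\frac12\sum_{\theta\in\{\pm e_1,\dots,\pm e_N\}}h_K(\theta)\,\theta .
\]
Finitely many boxes which meet pairwise have a common point, because this holds for intervals. We would therefore like to surround the values of $f$ by small boxes, in such a way that the boxes of nearby values meet.

\begin{defn}
A finite set $S\subseteq\ell_q^N$ \emph{has $\Lambda$-boxes} if for each $r>0$ there are vectors $w_u\in\R_+^N$, $u\in S$, with $\|w_u\|_q\le\Lambda r$ and
\[
|u-v|\le w_u+w_v\qquad\text{whenever }u,v\in S\text{ and }\|u-v\|_q\le r.
\]
\end{defn}

The inequality says that the boxes $[u-w_u,u+w_u]$ and $[v-w_v,v+w_v]$ meet. It is a single-scale, coordinatewise form of the inequality defining a Haj\l asz gradient \cite{Hajlasz}.

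\begin{thm}\label{thm:steiner}
Let $f:A\to\ell_q^N$ be $1$-Lipschitz, and suppose that $f(A)$ has $\Lambda$-boxes with $\Lambda\ge1$. Then $f$ has a $600\Lambda$-Lipschitz extension $F:X\to\ell_q^N$.
\end{thm}

\begin{proof}
Fix $r>0$ and use the definition at scale $12r$. This gives boxes $Q_a=[f(a)-w_a,f(a)+w_a]$ for $a\in A$, with $\|w_a\|_q\le12\Lambda r$, such that $Q_a$ meets $Q_b$ whenever $d(a,b)\le12r$. For $\rho(x)\le4r$ and $4r\le t\le6r$, set
\[
K(x,t)=\bigcap_{a\in A:\ d(x,a)\le t}Q_a .
\]
The boxes in this intersection meet pairwise and include $Q_{a(x)}$. So $K(x,t)$ is a nonempty box inside $Q_{a(x)}$, and it shrinks as $t$ grows. Define
\[
F_r(x)=\frac1r\int_{4r}^{5r}s(K(x,t))\,dt .
\]
Then $F_r(x)\in Q_{a(x)}$, and hence $\|F_r(x)-f(a(x))\|_q\le12\Lambda r$.

Now let $\rho(x),\rho(y)\le4r$ and $\eta=d(x,y)\le r$. By the triangle inequality, $K(x,t+\eta)\subseteq K(y,t)$ for $t\in[4r,5r]$. Fix $\theta=\pm e_i$ and write $h(x,t)=h_{K(x,t)}(\theta)$, which is nonincreasing in $t$. Then
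\begin{align*}
\int_{4r}^{5r}\big(h(x,t)-h(y,t)\big)\,dt
&\le\int_{4r}^{5r}\big(h(x,t)-h(x,t+\eta)\big)\,dt\\
&=\int_{4r}^{4r+\eta}h(x,t)\,dt-\int_{5r}^{5r+\eta}h(x,t)\,dt\\
&\le\eta\big(h(x,4r)-h(x,6r)\big)\ \le\ 2\eta\,w_{a(x)}(i).
\end{align*}
The last step holds because both boxes lie in $Q_{a(x)}$. The same estimate holds with $x$ and $y$ exchanged. The formula for the Steiner point now gives
\[
|F_r(x)-F_r(y)|\le\frac\eta r\big(w_{a(x)}+w_{a(y)}\big).
\]
Taking norms, $\|F_r(x)-F_r(y)\|_q\le24\Lambda\eta$. We conclude by Lemma~\ref{lem:reduction} with $L=24\Lambda$.
\end{proof}

\begin{rem}
Every $S$ has $O(\SEP(S))$-boxes. Indeed, take a random partition with parts of diameter $O(\SEP(S)\,r)$ which separates points within distance $r$ with probability at most $\frac12$. Let $\xi_u$ be a representative of the part of $u$, and set $w_u=2\,\E|\xi_u-u|$. So Theorem~\ref{thm:steiner} and \cite{NRen} already give an $O(q^2\sqrt{\log n})$-Lipschitz extension. The next two sections remove the dependence on $q$, and they do not use \cite{NRen}.
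\end{rem}

\section{Small Boxes from Overlapping Distributions}\label{sec:boxes}

The argument in the remark asks nearby points to choose the same representative with constant probability. In $\ell_q^N$ much less is needed. We can define $w_u$ by a $q$-th moment, and then an event of probability $e^{-O(q)}$ costs only a constant factor. The following theorem provides such an overlap. It is proved in Section~\ref{sec:cutting}.

\begin{thm}\label{thm:kernel}
Let $S\subseteq\ell_q^N$ have at most $n$ points, and let $R>0$. There are finitely supported probability measures $(\nu_u)_{u\in S}$ on $\R^N$ such that
\[
\big(\E_{\xi\sim\nu_u}\|\xi-u\|_q^q\big)^{1/q}\le24R\qquad\text{for all }u\in S,
\]
and
\[
\Aff(\nu_u,\nu_v)\ge\exp\Big(-300\,q\log n\cdot\frac{\|u-v\|_q^2}{R^2}\Big)\qquad\text{whenever }\|u-v\|_q\le\frac R{2q}.
\]
\end{thm}

\begin{lem}\label{lem:boxes}
Every $S\subseteq\ell_q^N$ with at most $n$ points has $O(\Lambda)$-boxes, where $\Lambda=\min(\sqrt{\log n},\,1+\frac{\log n}q)$.
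\end{lem}

\begin{proof}
Fix $r>0$. We first find measures $\nu_u$ such that
\begin{equation}\label{eq:overlap}
\big(\E_{\xi\sim\nu_u}\|\xi-u\|_q^q\big)^{1/q}=O(\Lambda r),\qquad\text{and}\qquad\Aff(\nu_u,\nu_v)\ge e^{-q}\ \text{ if }\|u-v\|_q\le r.
\end{equation}
If $q\le\sqrt{\log n}$, then $\Lambda=\sqrt{\log n}$, and Theorem~\ref{thm:kernel} with $R=18r\sqrt{\log n}$ gives \eqref{eq:overlap}.

If $q>\sqrt{\log n}$, let $\nu_u$ be the measure on $S$ with $\nu_u(z)$ proportional to $e^{-q\|z-u\|_q/r}$. When $\|u-v\|_q\le r$ we have $\nu_v\ge e^{-2q}\nu_u$, so the affinity is at least $e^{-q}$. The normalizing sum is at least $1$, and therefore
\[
\nu_u\Big(\|\xi-u\|_q>\frac rq(\log n+t)\Big)\le e^{-t}\qquad(t\ge0).
\]
A standard exponential variable has $L_q$ norm at most $q$. Hence the moment in \eqref{eq:overlap} is at most $r(1+\frac{\log n}q)\le3\Lambda r$.

Now set $\sigma_u(i)=(\E_{\xi\sim\nu_u}|\xi_i-u_i|^q)^{1/q}$, so that $\|\sigma_u\|_q=O(\Lambda r)$. Suppose $\|u-v\|_q\le r$ and $\delta=|u_i-v_i|>0$. Let $E$ be the event $|\xi_i-u_i|\ge\delta/2$. On its complement we have $|\xi_i-v_i|\ge\delta/2$. The Cauchy--Schwarz and Markov inequalities give
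\[
e^{-q}\le\Aff(\nu_u,\nu_v)\le\sqrt{\nu_u(E)}+\sqrt{\nu_v(E^c)}\le2\Big(\frac{2\max(\sigma_u(i),\sigma_v(i))}{\delta}\Big)^{q/2}.
\]
Thus $\delta\le4e^2\max(\sigma_u(i),\sigma_v(i))$, and we may take $w_u=4e^2\sigma_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the target $\ell_q^N$, combine Lemma~\ref{lem:boxes} with Theorem~\ref{thm:steiner}. For a general $L_q$ we may assume $|A|\ge2$. Let $\gamma$ be the least distance between distinct points of $A$. Choose simple functions $f'(a)$ with $\|f(a)-f'(a)\|_q\le\gamma/(2n)$. The map $f'$ is $2$-Lipschitz, and its values lie in the span of finitely many disjoint indicator functions. This span is isometric to some $\ell_q^N$, so $f'$ extends with the required constant. To this extension we add the $1$-Lipschitz map
\[
x\mapsto\sum_{a\in A}\Big(1-\frac{d(x,a)}\gamma\Big)_+\big(f(a)-f'(a)\big).\qedhere
\]
\end{proof}

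\section{Random Cutting Planes with an Entropy Budget}\label{sec:cutting}

In this section we prove Theorem~\ref{thm:kernel}. We may assume $|S|\ge2$.

Here is the idea. We try to locate an unknown $u\in S$ by proposing the coordinatewise median of the remaining candidates. The point $u$ replies with a random coordinate half-space which contains $u$ and misses the median. Each reply discards half of the candidates, so there are at most $\log_2n$ replies, and $\nu_u$ is the law of the last proposal. If the reply probabilities depend smoothly on $u$, the affinity lost in one round is \emph{quadratic} in $\|u-v\|_q$. This is why the square root of $\log n$ appears. A similar mechanism drives private multiplicative weights and adaptive composition in differential privacy \cite{HR,DRV}. Tracking the affinity along a protocol is familiar from \cite{BJKS}, and coordinate cuts at quantiles were used for $\ell_\infty$ by Indyk \cite{Indyk}.

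Two refinements give the stated dependence on $q$. First, we allow deep cuts, which keep only a $2^{-j}$ fraction of the candidates and so are worth $j$ bits. Second, the candidates will be \emph{pairs} of points, because the affinity is determined by the runs in which $u$ and $v$ give the same replies.

\paragraph{States.} Let
\[
\cP=\{(u,v)\in S\times S:\|u-v\|_q\le R/(2q)\},
\]
which includes the diagonal. A \emph{state} is a probability measure $\mu$ on $\cP$. Its \emph{center} $c\in\R^N$ has as $c_i$ a median of $u_i$ under $(u,v)\sim\mu$, chosen among the $i$-th coordinates of points of $S$. For $\theta\in\{\pm e_1,\dots,\pm e_N\}$ and integers $j\ge1$, define
\begin{gather*}
y_\theta(u)=\langle\theta,u-c\rangle_+,\qquad Y_\theta(u,v)=\min(y_\theta(u),y_\theta(v)),\\
t_{\theta,j}=\min\{t\ge0:\mu(Y_\theta>t)\le2^{-j}\},\qquad g_{\theta,j}=t_{\theta,j+1}-t_{\theta,j},\qquad b_{\theta,j}=\sqrt{\min(j,q)}\;g_{\theta,j}.
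\end{gather*}
We have $t_{\theta,1}=0$ by the choice of $c$. A \emph{cut} is an index $\alpha=(\theta,j)$ with $g_\alpha>0$. There are finitely many cuts, and each satisfies
\begin{equation}\label{eq:quantile}
\mu(Y_\theta>t_{\theta,j})\le2^{-j},\qquad\mu(Y_\theta\ge t_{\theta,j+1})\ge2^{-j-1}.
\end{equation}
The \emph{width} of the state is
\[
B=\Big(\sum_{\alpha=(\theta,j)}2^{-j}b_\alpha^q\Big)^{1/q}.
\]

\paragraph{Replies.} Let $\varepsilon=(8Nq^{q/2}\diam(S)^q)^{-1}$. In the state $\mu$, a point $u\in S$ replies with the cut $\alpha=(\theta,j)$ with probability
\[
p_u(\alpha)=\varepsilon\,b_\alpha^{q-2}g_\alpha^2\,\chi_\alpha(u)^2,\qquad\text{where}\quad\chi_\alpha(u)=\Big[\frac{2(y_\theta(u)-t_{\theta,j})}{g_\alpha}-1\Big]_0^1 .
\]
With the remaining probability it replies ``pass''. Since $\sum_jg_{\theta,j}\le\diam(S)$ for each $\theta$, the choice of $\varepsilon$ gives $p_u(\mathrm{pass})\ge\frac34$. Hence
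\[
\kappa(u,v):=1-\Aff(p_u,p_v)\in[0,\tfrac14].
\]
A pair $(u,v)\in\cP$ replies according to the probability measure
\[
p_{uv}=\frac{\sqrt{p_up_v}}{1-\kappa(u,v)} .
\]
Note that $p_{uu}=p_u$. If $(u,v)\sim\mu$ and $\omega\sim p_{uv}$, we write $\mu_\omega$ for the conditional law of $(u,v)$ given the reply $\omega$.

The next lemma describes one round. A narrow state has an accurate center, while in a wide state the loss of affinity can be charged to a loss of Shannon entropy, denoted $\Ent$. The proof is in Appendix~\ref{app:round}.

\begin{lem}\label{lem:round}
Every state $\mu$ satisfies the following.
\begin{itemize}\itemsep2pt
\item[(i)] (Accuracy) $\E_\mu\sum_\theta Y_\theta^q\le4\,(6\sqrt q\,B)^q$.
\item[(ii)] (Progress) $\Ent(\mu)-\E_\omega\Ent(\mu_\omega)\ge\varepsilon B^q/3$.
\item[(iii)] (Stability) If $B\ge R/\sqrt q$, then
$\displaystyle\sum_{(u,v)\in\cP,\ u\ne v}\mu(u,v)\frac{\kappa(u,v)}{\|u-v\|_q^2}\le\frac{8q}{R^2}\,\varepsilon B^q$.
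\end{itemize}
\end{lem}

\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
$\mathtt{CutAtMedian}(\pi,T)$, run with a hidden pair $(u,v)\in\cP$.
\begin{enumerate}\itemsep0pt
\item Start from $\mu=\pi$, a state of full support.
\item If $B<R/\sqrt q$, or if $T$ replies have been received, output the center $c$ and stop.
\item Otherwise receive a reply $\omega\sim p_{uv}$, replace $\mu$ by $\mu_\omega$, and return to step 2.
\end{enumerate}
\end{minipage}}
\end{center}

The hidden pair always has positive mass under the current state, so the update is well defined. The states and the output are functions of the \emph{transcript}, by which we mean the sequence of replies. There are finitely many transcripts. Let $P_{uv}$ be their law when the hidden pair is $(u,v)$, and write $P_u=P_{uu}$.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
We first prove both estimates on average over $\pi$, and then remove the average by convex duality.

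\textbf{The entropy budget.} Draw the hidden pair from $\pi$. At each round, the current state is then the conditional law of the pair given the replies so far. Below, $\sum_k$ runs over the rounds in which a reply is received, and $B_k,\kappa_k$ refer to the state at the start of round $k$. Since $\Ent(\pi)\le2\log n$ and entropy is nonnegative, Lemma~\ref{lem:round}(ii) telescopes to
\begin{equation}\label{eq:budget}
\E\sum_k\varepsilon B_k^q\le6\log n .
\end{equation}

\textbf{The error.} Each term in \eqref{eq:budget} is at least $\varepsilon(R/\sqrt q)^q$. So the probability of receiving $T$ replies tends to $0$ as $T\to\infty$. In every state $\sum_\theta Y_\theta^q\le N\diam(S)^q$. Hence we can fix $T$ so large that the runs with $T$ replies contribute at most $(6R)^q$ to the expected final value of $\sum_\theta Y_\theta^q$. All other runs end with $B<R/\sqrt q$, and by Lemma~\ref{lem:round}(i) they contribute at most $4(6R)^q$. On the diagonal we have $\sum_\theta Y_\theta(u,u)^q=\|c-u\|_q^q$. Therefore
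\begin{equation}\label{eq:error}
\sum_{u\in S}\pi(u,u)\,\E_{P_u}\|c-u\|_q^q\le5\,(6R)^q .
\end{equation}

\textbf{The affinity.} By the definition of $p_{uv}$, each transcript $\tau$ satisfies
\[
\sqrt{P_u(\tau)P_v(\tau)}=P_{uv}(\tau)\prod_k\big(1-\kappa_k(u,v)\big).
\]
Sum over $\tau$, and use Jensen's inequality together with $1-\kappa\ge e^{-2\kappa}$ for $\kappa\in[0,\frac14]$. This gives
\[
-\log\Aff(P_u,P_v)\le2\,\E_{P_{uv}}\sum_k\kappa_k(u,v).
\]
Now average over $\pi$ and apply Lemma~\ref{lem:round}(iii) in each round, conditionally on the earlier replies. By \eqref{eq:budget},
\begin{equation}\label{eq:affinity}
\sum_{(u,v)\in\cP,\ u\ne v}\pi(u,v)\,\frac{-\log\Aff(P_u,P_v)}{\|u-v\|_q^2}\le\frac{16q}{R^2}\,\E\sum_k\varepsilon B_k^q\le\frac{96\,q\log n}{R^2}.
\end{equation}

\textbf{Removing the average.} Associate with the procedure the vector $\ell\in\R_+^{\cP}$ given by
\[
\ell(u,u)=\frac{\E_{P_u}\|c-u\|_q^q}{5(6R)^q},\qquad
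\ell(u,v)=\frac{-R^2\log\Aff(P_u,P_v)}{100\,q\log n\cdot\|u-v\|_q^2}\quad(u\ne v).
\]
By \eqref{eq:error} and \eqref{eq:affinity} we have $\langle\pi,\ell\rangle\le2$. If $\pi'$ is any probability measure on $\cP$, we can take $\pi=\frac45\pi'+\frac15\,\mathrm{Unif}(\cP)$ and obtain a procedure with $\langle\pi',\ell\rangle\le\frac52$. It follows that the convex hull of all the vectors $\ell$ meets $(-\infty,3)^{\cP}$. Otherwise a separating hyperplane would give a probability measure $\pi'$ with $\langle\pi',\ell\rangle\ge3$ for every $\ell$.

So there are finitely many procedures, indexed by $m$, and convex weights $\lambda_m$ with $\sum_m\lambda_m\ell^m\le3$ in every coordinate. Let $\nu_u$ be the law of the output when procedure $m$ is chosen with probability $\lambda_m$ and run with the hidden pair $(u,u)$. Then
\[
\E_{\xi\sim\nu_u}\|\xi-u\|_q^q\le15\,(6R)^q\le(24R)^q .
\]
By Cauchy--Schwarz, merging outcomes cannot decrease the affinity. Hence, for $(u,v)\in\cP$,
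\[
\Aff(\nu_u,\nu_v)\ge\sum_m\lambda_m\Aff(P^m_u,P^m_v)\ge\exp\Big(\sum_m\lambda_m\log\Aff(P^m_u,P^m_v)\Big).
\]
The last exponent is at least $-300\,q\log n\cdot\|u-v\|_q^2/R^2$, as required.
\end{proof}

\section{Optimal Separating Partitions}\label{sec:sep}

Theorem~\ref{thm:kernel} makes $u\mapsto\nu_u$ Lipschitz in total variation. We turn this into a partition by correlated sampling, as in Kleinberg and Tardos \cite{KT}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:sep}]
Every $n$-point metric space has separation modulus $O(\log n)$ \cite{Bartal}, so assume $q\le\log n$. Approximating by simple functions changes all distances by a factor arbitrarily close to $1$, so assume also that $S\subseteq\ell_q^N$. Given $D>0$, apply Theorem~\ref{thm:kernel} with $R=D/192$ and set
\[
m_u(z)=\nu_u(z)\cdot\Big[2-\frac{\|z-u\|_q}{48R}\Big]_0^1 .
\]
The measure $m_u$ is supported within distance $D/2$ of $u$. By Markov's inequality its mass is at least $\frac12$.

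Let $(z_k,t_k)_{k\ge1}$ be independent uniform samples from $(\bigcup_u\operatorname{supp}\nu_u)\times[0,1]$. Label each $u$ by the first $k$ with $t_k<m_u(z_k)$, and partition $S$ by labels. Each part has diameter at most $D$. Considering the first sample accepted by $u$ or $v$, we see that these points are separated with probability
\[
\frac{\sum_z|m_u(z)-m_v(z)|}{\sum_z\max(m_u(z),m_v(z))}\le2\|\nu_u-\nu_v\|_1+\frac{\|u-v\|_q}{24R}.
\]
If $\|u-v\|_q\le R/(2q)$, then Cauchy--Schwarz gives
\[
\|\nu_u-\nu_v\|_1\le2\sqrt{1-\Aff(\nu_u,\nu_v)^2}\le2\sqrt{600\,q\log n}\cdot\frac{\|u-v\|_q}R .
\]
Otherwise $1<2q\|u-v\|_q/R\le2\sqrt{q\log n}\,\|u-v\|_q/R$. In both cases the separation probability is $O(\sqrt{q\log n})\cdot\|u-v\|_q/D$.
\end{proof}

The matching lower bound is the usual hypercube argument, applied in the span of the Rademacher functions.

\begin{lem}
$\SEP^n(L_q)=\Omega(\min(\sqrt{q\log n},\log n))$.
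\end{lem}

\begin{proof}
Let $k=\lfloor\log_2n\rfloor$. A two-point space has modulus $1$, so we may assume $k\ge8$. Identify $x\in\{0,1\}^k$ with $\sum_ix_i\epsilon_i\in L_q$, where the $\epsilon_i$ are independent random signs. The edges of the cube then have length $1$. Put $p=\min(q,k/4)$ and $l=\lfloor p/2\rfloor\ge p/4$. If $x$ and $y$ differ in $j>k/4$ coordinates, then
\[
\|x-y\|_{L_q}^{2l}\ge\E\Big(\sum_{i\le j}\epsilon_i\Big)^{2l}\ge\binom jl\frac{(2l)!}{2^l}\ge\Big(\frac{2jl}{e^2}\Big)^l .
\]
Thus $\|x-y\|_{L_q}>D:=\sqrt{kp/8}/e$.

Consider a part $C$ of diameter at most $D$, and fix $z\in C$. Each $x\in C$ differs from $z$ in at most $k/4$ coordinates, so at most $k/4$ of its neighbors are closer to $z$ in Hamming distance. Hence $C$ contains at most $k|C|/4$ edges. So every partition into such parts cuts at least half of the $k2^{k-1}$ edges. For a random partition, some edge is cut with probability at least $\frac12$, and the modulus is at least $D/2$.
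\end{proof}

\begin{thebibliography}{CCGGP98}\small

\bibitem[AS94]{AS} S. Aida and D. Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.} 1, 1994.

\bibitem[Bar96]{Bartal} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.

\bibitem[BJKS04]{BJKS} Z. Bar-Yossef, T. S. Jayram, R. Kumar and D. Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.} 68, 2004.

\bibitem[BKLLS18]{BKLLS} S. Bubeck, B. Klartag, Y. T. Lee, Y. Li and M. Sellke. Chasing nested convex bodies nearly optimally. arXiv:1811.00999, 2018.

\bibitem[CCGGP98]{CCGGP} M. Charikar, C. Chekuri, A. Goel, S. Guha and S. Plotkin. Approximating a finite metric by a small number of tree metrics. FOCS 1998.

\bibitem[DRV10]{DRV} C. Dwork, G. Rothblum and S. Vadhan. Boosting and differential privacy. FOCS 2010.

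\bibitem[Haj96]{Hajlasz} P. Haj\l asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5, 1996.

\bibitem[HR10]{HR} M. Hardt and G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.

\bibitem[Ind01]{Indyk} P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. \emph{J. Comput. Syst. Sci.} 63, 2001.

\bibitem[JL84]{JL} W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.} 26, 1984.

\bibitem[JLS86]{JLS} W. B. Johnson, J. Lindenstrauss and G. Schechtman. Extensions of Lipschitz maps into Banach spaces. \emph{Israel J. Math.} 54, 1986.

\bibitem[KPS25]{KPS} R. Krauthgamer, N. Petruschka and S. Sapir. The power of recursive embeddings for $\ell_p$ metrics. arXiv:2503.18508, 2025.

\bibitem[KT02]{KT} J. Kleinberg and \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM} 49, 2002.

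\bibitem[LN05]{LN} J. R. Lee and A. Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160, 2005.

\bibitem[MN06]{MN} M. Mendel and A. Naor. Some applications of Ball's extension theorem. \emph{Proc. Amer. Math. Soc.} 134, 2006.

\bibitem[Nao26]{Naor26} A. Naor. De-H\"oldering factorization. arXiv:2609.07564, 2026.

\bibitem[NRa17]{NRab} A. Naor and Y. Rabani. On Lipschitz extension from finite subsets. \emph{Israel J. Math.} 219, 2017. arXiv:1506.04398.

\bibitem[NRe26]{NRen} A. Naor and K. Ren. Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$. \emph{Ars Inveniendi Analytica}, Paper No. 2, 2026. arXiv:2502.10543.

\bibitem[Ope26]{OpenAI} OpenAI. Metric Markov cotype two of $\ell_1$. Preprint, github.com/openai/math, 2026.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:reduction}}

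Set $F=f$ on $A$. For $x\notin A$, define
\[
F(x)=\sum_{j\in\mathbb Z}\psi_j(x)F_{2^j}(x),\qquad\psi_j(x)=\big(1-|\log_2\rho(x)-j|\big)_+ .
\]
The weights sum to $1$, at most two are nonzero, and $\psi_j(x)>0$ forces $\rho(x)/2<2^j<2\rho(x)$. So $F$ is well defined, and (i) gives $\|F(x)-f(a(x))\|\le2L\rho(x)$ for all $x\in X$. Take $x\ne y$ with $\rho(y)\le\rho(x)$, and let $\eta=d(x,y)$.

\textbf{Distant points.} If $\eta>\rho(x)/4$, then
\[
\|F(x)-F(y)\|\le2L(\rho(x)+\rho(y))+d(a(x),a(y))\le(2L+1)\cdot8\eta+\eta\le25L\eta .
\]

\textbf{Nearby points.} If $\eta\le\rho(x)/4$, then $\rho(y)\ge\frac34\rho(x)>0$. At most four indices $j$ have $\psi_j(x)+\psi_j(y)>0$, and they satisfy $\frac38\rho(x)<2^j<2\rho(x)$. For these $j$, both points lie in the domain of $F_{2^j}$, we have $\eta\le2^j$, and
\[
|\psi_j(x)-\psi_j(y)|\le\log_2\frac{\rho(x)}{\rho(y)}\le\frac{2\eta}{\rho(x)}.
\]
Summing over these indices,
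\[
F(x)-F(y)=\sum_j\psi_j(y)\big(F_{2^j}(x)-F_{2^j}(y)\big)+\sum_j\big(\psi_j(x)-\psi_j(y)\big)\big(F_{2^j}(x)-f(a(x))\big).
\]
By (ii) the first sum has norm at most $L\eta$. By (i) the second has norm at most $16L\eta$. \qed

\section{Analysis of One Round of $\mathtt{CutAtMedian}$}\label{app:round}

Here we prove the three parts of Lemma~\ref{lem:round}.

\subsection{Accuracy}

This is a discrete Hardy inequality. It plays the role of the $\sqrt q$ growth of moments under a log-Sobolev inequality \cite{AS}.

Fix $\theta$ and drop it from the notation. Consider a pair in the support of $\mu$ with $Y>0$. Let $J$ be the largest $j$ with $Y>t_j$. It exists because $t_1=0$ and $t_j$ eventually equals the maximum of $Y$ on the support. Then $Y\le t_{J+1}=\sum_{j\le J}g_j$. Define $M\ge0$ by
\[
M^q=\sum_{j\le J}2^{(J-j)/2}\,b_j^q ,
\]
so that $b_j\le2^{-(J-j)/(2q)}M$ for $j\le J$. Using $1-2^{-t}\ge t/2$ for $t\in[0,1]$, we get
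\[
Y\le M\sum_{j\le J}\frac{2^{-(J-j)/(2q)}}{\sqrt{\min(j,q)}}\le M\Big(\sum_{j\le q}\frac1{\sqrt j}+\frac1{\sqrt q}\sum_{l\ge0}2^{-l/(2q)}\Big)\le6\sqrt q\,M .
\]
When $Y=0$, set $J=M=0$. Since $\mu(J=j+l)\le\mu(Y>t_{j+l})\le2^{-j-l}$,
\[
\E_\mu M^q\le\sum_{j\ge1}b_j^q\sum_{l\ge0}2^{l/2}\,2^{-j-l}\le4\sum_{j\ge1}2^{-j}b_j^q .
\]
Summing over $\theta$ proves (i).

\subsection{Progress}

The expected loss of entropy is the mutual information between the pair and the reply, so
\[
\Ent(\mu)-\E_\omega\Ent(\mu_\omega)=\sum_\omega\Pr(\omega)\,\mathrm{KL}(\mu_\omega\,\|\,\mu).
\]
All terms are nonnegative, and we discard the one for ``pass''. Let $\alpha=(\theta,j)$ be a cut. A pair can reply $\alpha$ only if $\chi_\alpha(u)$ and $\chi_\alpha(v)$ are both positive, which implies $Y_\theta>t_{\theta,j}$. By \eqref{eq:quantile}, $\mu_\alpha$ is therefore supported on a set of $\mu$-measure at most $2^{-j}$, and $\mathrm{KL}(\mu_\alpha\,\|\,\mu)\ge j\log2$.

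On the other hand, a pair with $Y_\theta\ge t_{\theta,j+1}$ has $\chi_\alpha(u)=\chi_\alpha(v)=1$. By \eqref{eq:quantile} again, $\Pr(\alpha)\ge2^{-j-1}\varepsilon b_\alpha^{q-2}g_\alpha^2$. Since $jg_\alpha^2\ge b_\alpha^2$, the mutual information is at least
\[
\frac{\log2}2\,\varepsilon\sum_{\alpha=(\theta,j)}2^{-j}b_\alpha^q\ge\frac{\varepsilon B^q}3 .
\]
This proves (ii).

\subsection{Stability}

Fix $(u,v)\in\cP$ and let $\eta=\|u-v\|_q$. The vector $(\sqrt{p_u(\alpha)})_\alpha$, indexed by the cuts, has Euclidean norm $z_u\le\frac12$, and $\sqrt{p_u(\mathrm{pass})}=\sqrt{1-z_u^2}$. The function $\sqrt{1-z^2}$ is $1$-Lipschitz on $[0,\frac12]$. So in the formula $\kappa(u,v)=\frac12\sum_\omega(\sqrt{p_u(\omega)}-\sqrt{p_v(\omega)})^2$, the term for ``pass'' is at most the sum of the others. Hence
\[
\kappa(u,v)\le\varepsilon\sum_\alpha b_\alpha^{q-2}g_\alpha^2\big(\chi_\alpha(u)-\chi_\alpha(v)\big)^2 .
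\]

For $\alpha=(\theta,j)$, let $\delta_\alpha$ be the length of the part of $[t_{\theta,j},t_{\theta,j+1}]$ lying between $y_\theta(u)$ and $y_\theta(v)$. Then $g_\alpha|\chi_\alpha(u)-\chi_\alpha(v)|\le2\delta_\alpha$. The lengths $\delta_\alpha$ with $\theta=\pm e_i$ sum to at most $|u_i-v_i|$, so $\sum_\alpha\delta_\alpha^q\le\eta^q$. Let $I$ be the set of cuts with $\chi_\alpha(u)\ne\chi_\alpha(v)$, and put $W=\sum_{\alpha\in I}b_\alpha^q$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\kappa(u,v)\le4\varepsilon\sum_{\alpha\in I}b_\alpha^{q-2}\delta_\alpha^2\le4\varepsilon\,W^{1-2/q}\,\eta^2 ,
\end{equation}
where the power of $W$ is read as $1$ if $q=2$.

It remains to bound $W$. The function $\chi_\alpha$ vanishes when $y_\theta\le t_{\theta,j}+g_\alpha/2$. So for $\alpha\in I$, the larger of $y_\theta(u)$ and $y_\theta(v)$ exceeds this value. If also $Y_\theta(u,v)\le t_{\theta,j}$, then $\delta_\alpha\ge g_\alpha/2$, and hence $b_\alpha\le2\sqrt q\,\delta_\alpha$. Therefore
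\[
W\le\sum_{\alpha=(\theta,j)}b_\alpha^q\,\mathbf 1\{Y_\theta(u,v)>t_{\theta,j}\}+(2\sqrt q\,\eta)^q .
\]
By \eqref{eq:quantile}, the sum has $\mu$-expectation at most $B^q$. The last term is also at most $B^q$, since $2\sqrt q\,\eta\le R/\sqrt q\le B$. Thus $\E_\mu W\le2B^q$. Finally, \eqref{eq:holder} and Jensen's inequality give
\[
\sum_{(u,v)\in\cP,\ u\ne v}\mu(u,v)\frac{\kappa(u,v)}{\|u-v\|_q^2}\le8\varepsilon B^{q-2}\le\frac{8q}{R^2}\,\varepsilon B^q ,
\]
which is (iii). \qed

\end{document}
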